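\documentclass[11pt]{amsart}
\usepackage{amssymb}
\usepackage{hyperref}

\newcommand{\nc}{\newcommand}
\nc{\ggo}{\mathfrak{g}} \nc{\sg}{\mathfrak{s}} \nc{\kg}{\mathfrak{k}} \nc{\pg}{\mathfrak{p}}
\nc{\lgo}{\mathfrak{l}} \nc{\qg}{\mathfrak{q}} \nc{\hg}{\mathfrak{h}} \nc{\mg}{\mathfrak{m}}
\nc{\vg}{\mathfrak{v}} \nc{\wg}{\mathfrak{w}} \nc{\zg}{\mathfrak{z}} \nc{\ag}{\mathfrak{a}}
\nc{\sog}{\mathfrak{so}} \nc{\sug}{\mathfrak{su}} \nc{\spg}{\mathfrak{sp}} \nc{\slg}{\mathfrak{sl}}
\nc{\RR}{\mathbb{R}} \nc{\CC}{\mathbb{C}} \nc{\HH}{\mathbb{H}}
\nc{\SO}{\mathrm{SO}} \nc{\SU}{\mathrm{SU}} \nc{\Spe}{\mathrm{Sp}} \nc{\Sl}{\mathrm{SL}}
\nc{\la}{\langle} \nc{\ra}{\rangle} \nc{\ip}{\langle\cdot,\cdot\rangle}
\nc{\ad}{\operatorname{ad}} \nc{\Ad}{\operatorname{Ad}} \nc{\tr}{\operatorname{tr}}
\nc{\Id}{\operatorname{Id}} \nc{\Ric}{\operatorname{Ric}} \nc{\scal}{\operatorname{scal}}
\nc{\eps}{\varepsilon} \nc{\mi}{\mathbf{i}}

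\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\title[Negative Ricci curvature on semisimple Lie groups]{Semisimple Lie groups with and without negative Ricci curvature}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
For fifty years, $\mathrm{SL}(2,\mathbb R)$ has been the only non-compact simple Lie group known to carry no left-invariant metric of negative Ricci curvature.
We show that there are infinitely many, among them $\mathrm{SO}(n,1)$ for all $n\geq7$, and that the obstruction is sharp.
Namely, a simple Lie algebra with Cartan decomposition $\mathfrak k\oplus\mathfrak p$ is an ideal of some metric Lie algebra of negative Ricci curvature if and only if $\dim\mathfrak k<3\dim\mathfrak p$.
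Moreover, for each $c<3$, all but finitely many simple Lie algebras with $\dim\mathfrak k\leq c\dim\mathfrak p$ carry such a metric themselves.
The same construction settles ten of the eleven cases left open by Dotti, Leite and Miatello in 1984.
The last section extends the obstruction to homogeneous spaces.
\end{abstract}

\maketitle

\section{Introduction}

Every manifold of dimension at least three has a complete metric of negative Ricci curvature \cite{Lo}.
For left-invariant metrics on a Lie group, existence depends only on the Lie algebra, and one would like to know which algebraic properties decide it (see the survey \cite{survey}).
This paper concerns the role of the simple factors.

Milnor \cite{M} proved that $\Sl(2,\RR)$ has no left-invariant metric with $\Ric<0$, whereas Leite and Dotti \cite{LDo} found one on $\Sl(n,\RR)$ for each $n\geq3$.
Dotti, Leite and Miatello \cite{DLM} showed that a unimodular group with such a metric is semisimple, and they constructed examples on the complex and the split simple groups.
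As recorded in \cite{LW}, twelve groups escaped their construction: $\Sl(2,\RR)$, $\Sl(2,\CC)$ and
\begin{equation}\label{ten}
\begin{gathered}
\Sl(3,\CC),\quad \SO(5,\CC),\quad \SO(7,\CC),\quad \Spe(3,\CC),\quad \Spe(4,\CC),\\
\Spe(5,\CC),\quad (G_2)_\CC,\quad \Spe(2,\RR),\quad \Spe(3,\RR),\quad \text{split }G_2.
\end{gathered}
\end{equation}
This result is often summarized by saying that most non-compact simple Lie groups are Ricci negative.
In the other direction, compact simple factors are excluded by a Bochner argument of Jablonski and Petersen \cite{JP}; see \cite{Bo,Ar} for quantitative versions.
To our knowledge, no non-compact simple group has been excluded since Milnor's example (cf.\ \cite[\S2.2]{survey}).

Outside the semisimple class, examples are abundant.
Solvable ones are studied in \cite{NN,DL}.
Will \cite{W1,W2} discovered examples with compact Levi factor, and E.~Lauret and Will \cite{LW} showed that every compact semisimple Lie algebra occurs in this way.
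Recently Li \cite{Li} extended these constructions to all faithful representations.
He also proved that adding a factor $\slg(2,\RR)$ to a non-zero Ricci negative Lie algebra gives another one.
Thus Milnor's obstruction disappears in products, and one might expect that only compact simple factors are forbidden.

Our main result shows that this is not so, and determines exactly which factors occur.

\begin{theorem}\label{thm:main}
For a real semisimple Lie algebra $\sg$, the following are equivalent.
\begin{enumerate}
\item[(i)] $\sg$ is an ideal of a Lie algebra admitting an inner product with $\Ric<0$.
\item[(ii)] $\sg$ is an ideal of a Lie algebra admitting an inner product with $\Ric\leq0$.
\item[(iii)] The Cartan decomposition $\kg\oplus\pg$ of each simple ideal of $\sg$ satisfies
\[
\dim\kg<3\dim\pg.
\]
\item[(iv)] For all large $m$, the sum $\sg^m=\sg\oplus\dots\oplus\sg$ admits an inner product with $\Ric<0$.
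\end{enumerate}
\end{theorem}

Inserting the dimensions of $\kg$ and $\pg$ for the classical groups gives the following.

\begin{corollary}\label{cor:list}
Let $p,q\geq1$ and $d=p^2+q^2-6pq$. None of the groups
\[
\SO(p,q)\ \text{ with } d\geq p+q,\qquad
\SU(p,q)\ \text{ with } d\geq 1,\qquad
\Spe(p,q)\ \text{ with } d\geq-\tfrac{p+q}2
\]
has a left-invariant metric with $\Ric\leq0$, and neither does its product with any Lie group.
This includes $\SO(n,1)$ for $n\geq7$, and $\SU(n,1)$ and $\Spe(n,1)$ for $n\geq6$.
\end{corollary}

The constant $3$ is also the threshold for the simple groups themselves.

\begin{theorem}\label{thm:simple}
Let $c<3$. All but finitely many real simple Lie algebras with $\dim\kg\leq c\dim\pg$ admit an inner product with $\Ric<0$.
\end{theorem}

For large $\SO(p,q)$, $\SU(p,q)$ and $\Spe(p,q)$ with $p\leq q$, the transition from existence to non-existence therefore takes place at $q/p=3+2\sqrt2$.
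The construction works for small groups too, and it covers the whole list \eqref{ten}.

\begin{theorem}\label{thm:split}
Every split or complex simple Lie algebra other than $\slg(2,\RR)$ and $\slg(2,\CC)$ admits an inner product with $\Ric<0$.
\end{theorem}

These results fall short of a complete list of the Ricci negative simple groups.
In particular, we do not decide the case of $\Sl(2,\CC)$, nor in general that of groups for which $\dim\kg/\dim\pg$ is just below $3$.

The number $3$ has a simple origin.
The standard metric attached to a Cartan involution has Ricci eigenvalues $\frac14$ on $\kg$ and $-\frac34$ on $\pg$, so condition (iii) says that its scalar curvature is negative on each simple ideal.
Given an arbitrary metric, we choose the Cartan involution by solving a harmonic map equation.
We then prove that the trace of the Ricci tensor with respect to the resulting standard metric is at least the scalar curvature of the latter (Theorem~\ref{thm:trace}).
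Conversely, by shrinking a subalgebra one can replace the Ricci tensor on its complement by its averages over irreducible submodules (Theorem~\ref{thm:shrink}), so that only traces need to be negative.

Section~\ref{sec:prelim} fixes notation and proves an elementary inequality.
The obstruction is established in Section~\ref{sec:obstruction}.
Section~\ref{sec:existence} gives the construction and completes the proof of Theorem~\ref{thm:main}.
Theorems~\ref{thm:simple} and \ref{thm:split} are proved in Section~\ref{sec:examples}, and Section~\ref{sec:isotropy} treats homogeneous spaces.

\section{Preliminaries}\label{sec:prelim}

All Lie algebras are real and finite dimensional; complex ones are regarded as real.
We refer to \cite{Kn} for their structure theory and classification.

\subsection{Ricci curvature}
Let $g$ be an inner product on a Lie algebra $\ggo$ with Killing form $B$, and let $\{E_r\}$ be a $g$-orthonormal basis.
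The mean curvature vector $Z$ is defined by $g(Z,X)=\tr\ad X$.
The Ricci tensor, which we always view as a bilinear form, is given by \cite[Cor.~7.38]{B}:
\begin{equation}\label{ric}
\begin{aligned}
\Ric(X,X)={}&-\tfrac12\sum_r g([X,E_r],[X,E_r])+\tfrac14\sum_{r,s}g([E_r,E_s],X)^2\\
&-\tfrac12B(X,X)-g([Z,X],X).
\end{aligned}
\end{equation}

\subsection{Cartan involutions}\label{subsec:cartan}
Let $\sg$ be semisimple, with Cartan involution $\theta$ and Cartan decomposition $\sg=\kg\oplus\pg$.
We write $X_\pg$ for the $\pg$-component of $X$.
The \emph{standard inner product} is $\la X,Y\ra=-B(X,\theta Y)$.
Norms $|\cdot|$, transposes and orthogonality refer to it unless another inner product is named.
We have
\begin{equation}\label{transpose}
(\ad X)^t=-\ad\theta X,\qquad \tr\big((\ad X)^t\ad X\big)=|X|^2.
\end{equation}

Let $\{e_i\}$ be an orthonormal basis contained in $\kg\cup\pg$, and set $w_{ij}(X)=B([e_i,e_j],X)^2$.
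The invariance of $B$ and \eqref{transpose} give
\begin{equation}\label{w}
w_{ij}(X)=\la[e_i,e_j],X\ra^2=\la[X,e_i],e_j\ra^2,\qquad \sum_{i,j}w_{ij}(X)=|X|^2.
\end{equation}
Suppose that $g=\la\Gamma\cdot,\cdot\ra$ with $\Gamma e_i=x_ie_i$.
For a vector $X$ with $\Gamma X=xX$, formula \eqref{ric} becomes
\begin{equation}\label{ricdiag}
\Ric(X,X)=\tfrac12\la\theta X,X\ra+\tfrac14\sum_{i,j}w_{ij}(X)\,\frac{x^2-x_i^2-x_j^2}{x_ix_j}.
\end{equation}
In particular, the standard inner product has Ricci operator $\frac12\theta-\frac14\Id$ and scalar curvature $\frac14(\dim\kg-3\dim\pg)$, as is well known (cf.\ \cite[\S6]{PRP}).

\subsection{An elementary inequality}
Let $\psi(a)=\frac{a^2-1}{a^2+1}$ for $a>0$. Note that $\psi(1/a)=-\psi(a)$.

\begin{lemma}\label{lem:ineq}
For all $a,b>0$,
\[
\frac{(a+b-1)^2}{ab}\geq1+\psi(a)+\psi(b),
\]
with equality only when $a=b=1$.
\end{lemma}

\begin{proof}
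Put $s=a+b$, $t=ab$ and $D=(1+a^2)(1+b^2)=s^2+(1-t)^2$.
Then $s\geq2\sqrt t$, and the difference between the two sides is
\[
\varphi(s,t)=\frac{(s-1)^2}{t}-1+\frac{2(1-t^2)}{D}.
\]
Suppose first that $t\leq\frac25$. Writing $u=s-1$ and using $s^2\geq4t$, we get
\begin{align*}
tD\varphi&=(s^2+1-3t+t^2)u^2-2ut+(2-3t)t^2\\
&\geq(1+t)u^2-2ut+(2-3t)t^2.
\end{align*}
This is positive, because $t>0$ and $(1+t)(2-3t)>1$.

Now suppose that $t>\frac25$. For $s\geq2\sqrt t$ we have $s>\frac54$ and $D\geq(1+t)^2$, so
\[
\frac t{2s}\,\frac{\partial\varphi}{\partial s}=1-\frac1s-\frac{2t(1-t^2)}{D^2}
>\frac15-\max\Big\{0,\frac{2t(1-t)}{(1+t)^3}\Big\}\geq\frac15-\frac12\Big(\frac57\Big)^3>0.
\]
Hence, for fixed $t$, the function $\varphi$ has a strict minimum at $s=2\sqrt t$, that is, at $a=b$.
Its value there is $(a-1)^4/(a^2(1+a^2))$.
\end{proof}

\section{Non-existence of Ricci negative inner products}\label{sec:obstruction}

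\subsection{Choice of the Cartan involution}
When $Y_0=0$, the next lemma is the existence of a minimal vector in a closed orbit, in the sense of Richardson and Slodowy \cite{RS}.
In our application, \eqref{harmonic} says that an equivariant map into the symmetric space of $\sg$ is harmonic, as in the work of Corlette \cite{C}.
We shall not need this interpretation.

\begin{lemma}\label{lem:harmonic}
Let $\sg$ be semisimple, let $Y_1,\dots,Y_N$ span $\sg$, and let $Y_0\in\sg$.
Then there is a Cartan involution $\theta$ such that
\begin{equation}\label{harmonic}
\sum_{r=1}^N[Y_r,\theta Y_r]+Y_0-\theta Y_0=0.
\end{equation}
If a compact group $Q$ of automorphisms of $\sg$ fixes $Y_0$ and $\sum_{r\geq1}Y_r\otimes Y_r$, then $\theta$ can be chosen to commute with $Q$.
\end{lemma}

\begin{proof}
By Cartan's fixed point theorem, some Cartan involution $\theta_0$ commutes with $Q$.
We use its standard inner product, and we let $V$ be the space of $Q$-fixed vectors in its $(-1)$-eigenspace.
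Define
\[
f(X)=\sum_{r\geq1}[e^{\ad X}Y_r,\theta_0e^{\ad X}Y_r]+(\Id-\theta_0)e^{\ad X}Y_0,\qquad X\in V.
\]
The vector $f(X)$ is fixed by $Q$ and satisfies $\theta_0f(X)=-f(X)$, so $f$ maps $V$ to $V$.
For $X\in V$, the operator $\ad X$ is symmetric and $\la[Y,\theta_0Y],X\ra=-\la[X,Y],Y\ra$ for all $Y$.
Therefore
\[
\la f(X),X\ra=-\sum_{r\geq1}\la(\ad X)e^{2\ad X}Y_r,Y_r\ra+2\la Y_0,X\ra.
\]
Since $\ad X$ anticommutes with $\theta_0$, its spectrum is symmetric about $0$.
By \eqref{transpose}, its largest eigenvalue $\lambda$ is then at least $|X|/\sqrt{\dim\sg}$.
The spanning hypothesis gives $c>0$ such that $\sum_{r\geq1}\la Y_r,u\ra^2\geq c$ for every unit vector $u$.
As $te^{2t}\geq-1$ for all real $t$, we obtain
\[
\la f(X),X\ra\leq-c\lambda e^{2\lambda}+\sum_{r\geq1}|Y_r|^2+2|Y_0||X|.
\]
This is negative on a large sphere, so $f$ has a zero $X\in V$ by Brouwer's theorem (if $V=0$, take $X=0$).
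Then $\theta=e^{-\ad X}\theta_0e^{\ad X}$ has the required properties.
\end{proof}

\subsection{The trace inequality}

\begin{theorem}\label{thm:trace}
Let $g$ be any inner product on a Lie algebra $\ggo$, and let $\sg$ be a semisimple ideal of $\ggo$.
There is a Cartan involution of $\sg$ such that
\begin{equation}\label{traceineq}
\sum_k\Ric(e_k,e_k)\geq\tfrac14(\dim\kg-3\dim\pg),
\end{equation}
where $\{e_k\}$ is an orthonormal basis of $\sg$ for the standard inner product.
If $\sg$ is simple and equality holds, then $\Ric$ is positive definite on $\kg$.
\end{theorem}

\begin{proof}
The Lie algebra $\ggo$ is the direct sum of $\sg$ and its centralizer.
Let $\overline X$ be the $\sg$-component of $X\in\ggo$, and put $A_X=\ad X|_\sg=\ad\overline X|_\sg$.
Apply Lemma~\ref{lem:harmonic} with $Y_r=\overline{E_r}$ and $Y_0=\overline Z$.
By \eqref{transpose}, the resulting involution $\theta$ satisfies
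\begin{equation}\label{balanced}
\sum_r[A_{E_r},A_{E_r}^t]=A_Z+A_Z^t .
\end{equation}
The left side does not depend on the $g$-orthonormal basis $\{E_r\}$.

Write $g|_\sg=\la P\cdot,\cdot\ra$, and choose the orthonormal basis $\{e_i\}$ so that $Pe_i=x_ie_i$.
For $\{E_r\}$ we take the vectors $e_i/\sqrt{x_i}$ together with a $g$-orthonormal basis $\{U_a\}$ of the $g$-orthogonal complement of $\sg$.
Set
\[
c_{ijk}=\la[e_i,e_j],e_k\ra^2,\qquad d_{ajk}=\la[U_a,e_j],e_k\ra^2.
\]
Clearly $c_{ijk}=c_{jik}$.
Also $c_{ijk}=\la[\theta e_i,e_k],e_j\ra^2$ by \eqref{transpose}, and $\{\theta e_i\}$ is again an orthonormal basis. Hence
\begin{equation}\label{symmetry}
\sum_ic_{ijk}=\sum_ic_{ikj}\qquad\text{for all }j,k.
\end{equation}

Let $\rho$ be the left side of \eqref{traceineq}.
We sum \eqref{ric} over the $e_k$ and discard the non-negative terms $g([U_a,U_b],e_k)^2$.
The Killing form of $\ggo$ restricts to that of $\sg$, so
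\begin{equation}\label{sumric}
\rho\geq\tfrac14\sum c_{ijk}\frac{x_k(x_k-x_i-x_j)}{x_ix_j}
+\tfrac12\sum d_{ajk}\frac{x_k(x_k-x_j)}{x_j}+\tfrac12\tr\theta-\tr(PA_Z).
\end{equation}
On the other hand, multiplying \eqref{balanced} by $P$ and taking traces gives
\begin{equation}\label{null}
\sum c_{ijk}\frac{x_k-x_j}{x_i}+\sum d_{ajk}(x_k-x_j)=2\tr(PA_Z).
\end{equation}
We insert into \eqref{sumric} the relations
\begin{align*}
\frac{x_k(x_k-x_i-x_j)}{x_ix_j}&=\frac{(x_i+x_j-x_k)^2}{x_ix_j}-2+\frac{x_k-x_j}{x_i}+\frac{x_k-x_i}{x_j},\\
\frac{x_k(x_k-x_j)}{x_j}&\geq x_k-x_j.
\end{align*}
Using $c_{ijk}=c_{jik}$ and \eqref{null}, we are left with
\[
\rho\geq\tfrac14\sum c_{ijk}\Big(\frac{(x_i+x_j-x_k)^2}{x_ix_j}-2\Big)+\tfrac12\tr\theta.
\]
By Lemma~\ref{lem:ineq}, the expression in parentheses is at least $-1+\psi(x_i/x_k)+\psi(x_j/x_k)$.
Now $\psi(x_j/x_k)$ is skew-symmetric in $j,k$, so $\sum c_{ijk}\psi(x_j/x_k)=0$ by \eqref{symmetry}.
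The same holds for $\psi(x_i/x_k)$, since $c_{ijk}=c_{jik}$. Consequently
\begin{equation}\label{final}
\rho\geq\tfrac12\tr\theta-\tfrac14\sum c_{ijk}.
\end{equation}
As $\tr\theta=\dim\kg-\dim\pg$ and $\sum c_{ijk}=\dim\sg$ by \eqref{transpose}, this is \eqref{traceineq}.

Suppose that $\sg$ is simple and that equality holds.
By Lemma~\ref{lem:ineq}, $x_i=x_j=x_k$ whenever $c_{ijk}\neq0$.
The eigenspaces of $P$ are thus ideals, so $P=x\Id$.
For $X\in\kg$, formula \eqref{ric} and the Ricci curvature of the standard inner product give
\[
\Ric(X,X)\geq\tfrac14|X|^2+\tfrac x2\Big\la\Big(\sum_a[A_{U_a},A_{U_a}^t]-A_Z-A_Z^t\Big)X,X\Big\ra.
\]
We may now take all the $e_i$ in $\kg\cup\pg$, and then $[A_{e_i},A_{e_i}^t]=0$.
So the last term vanishes by \eqref{balanced}.
\end{proof}

\section{Existence of Ricci negative inner products}\label{sec:existence}

In this section $\ggo$ is semisimple, with Cartan involution $\theta$, Cartan decomposition $\ggo=\kg\oplus\pg$ and standard inner product $\ip$.

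\subsection{Shrinking a subalgebra}
As in \cite{NN,W2,LW}, our inner products lie close to a degeneration.
Here the limiting Lie algebra is not Ricci negative.
We use the canonical variation \cite[\S9.G]{B}, corrected by a term of the same order as the size of the fibres.

Let $\lgo\subset\ggo$ be a $\theta$-invariant subalgebra.
It is reductive, and hence unimodular.
Its orthogonal complement $\qg$ is an $\lgo$-module under $\pi(X)=\ad X|_\qg$, and $\pi(X)^t=-\pi(\theta X)$.
For a subspace $W\subset\qg$ with orthogonal projection $\Pi_W$, we write $\tr_WT=\tr(\Pi_WT)$.

Let $\Gamma$ be a positive definite symmetric operator on $\qg$ commuting with $\theta$ and $\pi(\lgo)$.
Put $g_\Gamma=\la\Gamma\cdot,\cdot\ra$, and let $\{F_i\}$ be a $g_\Gamma$-orthonormal basis of $\qg$.
Define a symmetric operator $R_\Gamma$ on $\qg$ by
\[
\la R_\Gamma U,U\ra=\tfrac12\la\theta U,U\ra-\tfrac12\sum_ig_\Gamma([U,F_i]_\qg,[U,F_i]_\qg)+\tfrac14\sum_{i,j}g_\Gamma([F_i,F_j]_\qg,U)^2.
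\]
Choose the basis of \S\ref{subsec:cartan} inside $\lgo\cup\qg$, with $\Gamma e_i=x_ie_i$ for $e_i\in\qg$.
If $\Gamma U=xU$, then
\begin{equation}\label{Rdiag}
\la R_\Gamma U,U\ra=\tfrac12\la\theta U,U\ra+\tfrac14\sum_{e_i,e_j\in\qg}w_{ij}(U)\,\frac{x^2-x_i^2-x_j^2}{x_ix_j}.
\end{equation}

\begin{theorem}\label{thm:shrink}
Assume the following.
\begin{enumerate}
\item\label{item:l} $\lgo$ has an inner product $g_\lgo$ for which $\lgo\cap\kg$ and $\lgo\cap\pg$ are orthogonal, and whose Ricci tensor satisfies $\Ric_\lgo(X,X)<\tr\pi(X_\pg)^2$ for all non-zero $X\in\lgo$.
\item\label{item:q} $\tr_WR_\Gamma<0$ for every irreducible $\lgo$-submodule $W$ of $\qg$.
\end{enumerate}
Then $\ggo$ admits an inner product with $\Ric<0$.
\end{theorem}

\begin{proof}
Let $\{X_r\}$ be a $g_\lgo$-orthonormal basis contained in $\kg\cup\pg$.
Each $\pi_r=\pi(X_r)$ is symmetric or skew-symmetric.
On the space of symmetric operators of $\qg$, consider
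\[
\Delta A=\sum_r[\pi_r^t,[\pi_r,A]].
\]
The map $\Delta$ is self-adjoint for the trace form, and $\tr(A\,\Delta A)=\sum_r\tr([\pi_r,A]^t[\pi_r,A])$.
Its kernel therefore consists of the symmetric operators commuting with $\pi(\lgo)$.
So we can choose $A$ such that $R_0=R_\Gamma+\frac12\Delta A$ commutes with $\pi(\lgo)$.

We claim that $R_0$ is negative definite.
An eigenspace of $R_0$, with eigenvalue $\lambda$, contains an irreducible submodule $W$.
Since $W^\perp$ is also a submodule, $\Delta\Pi_W=0$.
Hence $\lambda\dim W=\tr_WR_0=\tr_WR_\Gamma<0$.

For small $\eps>0$ put $\Gamma_\eps=\Gamma+\eps A$, and let $\Ric_\eps$ be the Ricci tensor of
\[
g_\eps=\eps g_\lgo\oplus\la\Gamma_\eps\cdot,\cdot\ra\qquad\text{on }\ggo=\lgo\oplus\qg.
\]
We compute its limit as $\eps\to0$ from \eqref{ric}, in which $Z=0$.
Let $X\in\lgo$ and $U\in\qg$.
Note that $\pi(X)^t$ is also the $g_\Gamma$-adjoint of $\pi(X)$.

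First, $B(X,X)=B_\lgo(X,X)+\tr\pi(X)^2$, where $B_\lgo$ is the Killing form of $\lgo$.
Pairs of basis vectors in $\qg$ contribute $O(\eps^2)$ to the second sum in \eqref{ric}. Thus
\begin{align*}
\Ric_\eps(X,X)\longrightarrow{}&\Ric_\lgo(X,X)-\tfrac12\tr\big(\pi(X)^t\pi(X)\big)-\tfrac12\tr\pi(X)^2\\
&=\Ric_\lgo(X,X)-\tr\pi(X_\pg)^2.
\end{align*}

Next consider $\Ric_\eps(X,U)$.
We have $B(X,U)=0$, and all the terms involving some $X_r$ vanish because $[\lgo,\lgo]\subset\lgo$ and $[\lgo,\qg]\subset\qg$.
The rest of the second sum is $O(\eps)$.
Since $\ad\theta X\ad U$ maps $\lgo$ into $\qg$, we get
\[
\Ric_\eps(X,U)\longrightarrow-\tfrac12\sum_ig_\Gamma(\pi(X)F_i,[U,F_i]_\qg)=\tfrac12B(\theta X,U)=0.
\]

Finally, the terms of $\Ric_\eps(U,U)$ which involve no $X_r$ converge to $\la R_\Gamma U,U\ra$.
The others add up to
\[
\frac1{2\eps}\sum_r\big\la(\Gamma_\eps\pi_r\Gamma_\eps^{-1}\pi_r^t\Gamma_\eps-\pi_r^t\Gamma_\eps\pi_r)U,U\big\ra.
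\]
As $\pi_r^t=\pm\pi_r$ commutes with $\Gamma$, the operator in parentheses equals
\[
\eps(A\pi_r\pi_r^t-\pi_rA\pi_r^t+\pi_r\pi_r^tA-\pi_r^tA\pi_r)+O(\eps^2)=\eps[\pi_r^t,[\pi_r,A]]+O(\eps^2).
\]
Hence $\Ric_\eps(U,U)\to\la R_0U,U\ra$.

The forms $\Ric_\eps$ thus converge to a negative definite form, and so they are negative definite for small $\eps$.
\end{proof}

We will mostly take $\Gamma=\Id$.
Let $C=\sum_{e_i\in\lgo}\pi(e_i)^t\pi(e_i)$ be the Casimir operator of $\pi$ with respect to $B|_\lgo$.
For $U\in\qg$, \eqref{w} gives $\sum_{e_i,e_j\in\qg}w_{ij}(U)=|U|^2-2\la CU,U\ra$.
Then \eqref{Rdiag} yields $R_{\Id}=\frac12(\theta+C)-\frac14\Id$, an analogue of the formula of Wang and Ziller \cite{WZ} for standard compact homogeneous spaces.
So, for $\Gamma=\Id$, condition \eqref{item:q} reads
\begin{equation}\label{criterion}
\tr_W(\theta+C)<\tfrac12\dim W\qquad\text{for every irreducible submodule }W\subset\qg.
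\end{equation}

\subsection{Inner products on the subalgebra}
The next lemma will supply condition \eqref{item:l}.
It makes the compact directions negative by distorting a module on which they act, an idea also used in \cite{W1,W2,Li}.

\begin{lemma}\label{lem:fibre}
Let $\sg=\kg\oplus\pg$ be a non-compact simple Lie algebra.
There are $\kappa>0$ and an inner product on $\sg$ making $\kg$ and $\pg$ orthogonal such that
\[
\Ric(X,X)<\kappa B_\sg(X_\pg,X_\pg)\qquad\text{for all }X\neq0.
\]
If $\sg=\slg(2,\RR)$, such an inner product exists for every $\kappa>0$.
\end{lemma}

\begin{proof}
When $\kg$ and $\pg$ are orthogonal, $\theta$ is an isometric automorphism, so $\Ric(\kg,\pg)=0$.
For the first assertion it is therefore enough to make $\Ric$ negative on $\kg$.
In \eqref{ricdiag}, take $x_i=1$ on $\kg$ and give the basis vectors of $\pg$ the values $N,N^2,N^3,\dots$, where $N>1$.
For $X\in\kg$, we have $w_{ij}(X)=0$ unless $e_i$ and $e_j$ are distinct and lie both in $\kg$ or both in $\pg$. Hence
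\[
\Ric(X,X)\leq\tfrac12|X|^2-\tfrac{N-1}4\sum_{e_i\in\pg}|[X,e_i]|^2.
\]
Since $\kg$ acts faithfully on $\pg$, this is negative definite for large $N$.

For $\slg(2,\RR)$ let $e_1\in\kg$ and $e_2,e_3\in\pg$.
The Ricci tensor is diagonal in this basis \cite[\S4]{M}, and by \eqref{ricdiag} its entries are
\[
\frac{x_1^2-(x_2-x_3)^2}{4x_2x_3},\qquad\frac{x_2^2-(x_1+x_3)^2}{4x_1x_3},\qquad\frac{x_3^2-(x_1+x_2)^2}{4x_1x_2}.
\]
Take $(x_1,x_2,x_3)=(1,2+\delta,1)$ with $\delta>0$.
The first and third entries are negative, and the second tends to $0$ with $\delta$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
The implications (iv)$\Rightarrow$(i)$\Rightarrow$(ii) are trivial.

Assume (ii). Each simple ideal of $\sg$ is an ideal of the ambient Lie algebra, so Theorem~\ref{thm:trace} applies to it.
If it had $\dim\kg\geq3\dim\pg$, then $\Ric\leq0$ would force equality in \eqref{traceineq}.
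But then $\Ric$ would be positive on $\kg\neq0$. This proves (iii).

Assume (iii). An orthogonal sum of Ricci negative Lie algebras is Ricci negative, so we may suppose that $\sg=\kg\oplus\pg$ is simple. It is non-compact by (iii).
Let $\ggo=\sg^m$, with the same Cartan involution on each factor, and let $\lgo\simeq\sg$ be the diagonal.
Then $\qg=\sg\otimes\RR^{m-1}$, with $\lgo$ and $\theta$ acting on the first factor.
We have $\tr\pi(X)^2=(m-1)B_\sg(X,X)$, so condition \eqref{item:l} holds for large $m$ by Lemma~\ref{lem:fibre}.
Also $B|_\lgo=mB_\sg$, and hence $C=\frac1m\Id$.

Let $W\subset\qg$ be an irreducible submodule, so that $\dim W=\dim\sg$.
If $\sg$ is not complex, its adjoint representation is absolutely irreducible.
Then $W=\sg\otimes v$ for some $v$, and $\tr_W\theta=\dim\kg-\dim\pg$.
If $\sg$ is complex, then $\Pi_W$ is complex linear and $\theta$ is conjugate linear, so $\tr_W\theta=0=\dim\kg-\dim\pg$.
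In both cases \eqref{criterion} becomes
\[
\frac{\dim\kg-\dim\pg}{\dim\kg+\dim\pg}+\frac1m<\frac12,
\]
which holds for large $m$ by (iii). Theorem~\ref{thm:shrink} now gives (iv).
\end{proof}

\begin{remark}
For $\sg=\slg(2,\RR)$ the argument works for all $m\geq2$.
Thus $\Sl(2,\RR)\times\Sl(2,\RR)$ is Ricci negative although neither factor is.
Compare the example $\Sl(2,\RR)\times\Sl(3,\RR)$ of \cite{Li}.
\end{remark}

\section{Simple examples}\label{sec:examples}

\subsection{Split and complex Lie algebras}
Here we shrink a principal three-dimensional subalgebra.

\begin{proof}[Proof of Theorem~\ref{thm:split}]
Let $\ggo_0$ be split simple of rank at least two, with Chevalley generators $h_i,u_i,v_i$.
A Cartan involution is given by $\theta h_i=-h_i$ and $\theta u_i=-v_i$.
Let $\ggo$ be either $\ggo_0$ or $\ggo_0\oplus\mi\ggo_0$, with $\theta$ extended conjugate linearly in the second case.

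Let $h=\sum r_ih_i$ be the element on which all simple roots take the value $2$. The $r_i$ are positive.
The elements $h$, $\sum\sqrt{r_i}\,u_i$ and $\sum\sqrt{r_i}\,v_i$ span a $\theta$-invariant subalgebra $\lgo\simeq\slg(2,\RR)$.
By Kostant \cite{Ko}, $\ggo_0$ is a sum of irreducible $\lgo$-modules of dimensions $2m+1$, where $m$ runs over the exponents.
The exponent $1$ occurs once, and all the others are at least $2$.
As $\pi$ is non-trivial, $\tr\pi(X)^2$ is a positive multiple of $B_\lgo(X,X)$.
So condition \eqref{item:l} holds by Lemma~\ref{lem:fibre}.

Let $W\subset\qg$ be irreducible of dimension $2m+1$.
Put $I_m=\sum_{j=-m}^mj^2$ and $I=B(h/2,h/2)$.
Thus $I$ is the sum of the numbers $I_{m'}$ over all irreducible summands of $\ggo$.
The trace form of $W$ is $(I_m/I)B|_\lgo$, whence $\tr_WC=3I_m/I$.
The eigenspaces of $\ad h$ are orthogonal, and $\theta$ reverses the sign of the eigenvalue.
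Therefore $\tr_W\theta=\la\theta U,U\ra$, where $U\in W$ is a unit vector commuting with $h$.

If $\ggo=\ggo_0$, then $m\geq2$ and $U$ lies in the span of the $h_i$.
So $\tr_W(\theta+C)\leq-1+3<\frac52$.

If $\ggo$ is complex, each summand of $\ggo_0$ occurs twice in $\ggo$.
For $m\geq2$ this gives $I>2I_m$, so $\tr_W(\theta+C)<1+\frac32=\frac52$.
For $m=1$ we use $I\geq2(I_1+I_2)=24$ to get $\tr_W(\theta+C)\leq1+\frac14<\frac32$.

Thus \eqref{criterion} always holds, and Theorem~\ref{thm:shrink} applies.
\end{proof}

\subsection{The remaining classical Lie algebras}
Now we shrink a block diagonal subalgebra whose blocks have bounded size.

\begin{proof}[Proof of Theorem~\ref{thm:simple}]
We may assume that $c\geq1$.
By the classification and Theorem~\ref{thm:split}, it is enough to treat
\[
\sog(p,q),\qquad\spg(p,q),\qquad\sug(p,q),\qquad\sog^*(2n),\qquad\slg(n,\HH)
\]
for large $n$, where $n=p+q$ in the first three cases.
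Fix numbers $0<\sigma<\tau$ and an integer $b\geq5$ such that
\[
\frac{c-1}{c+1}<\sigma^2,\qquad\sigma+\frac2b\leq\tau,\qquad\gamma:=\tau^2+\frac1b<\frac12 .
\]
This is possible because $c<3$. The implied constants below do not depend on $n$, $p$ or $q$.

We realize $\ggo$ by $n\times n$ matrices over $\mathbb F=\RR$, $\CC$ or $\HH$ in the usual way, with $\theta X=-X^*$ and with a diagonal defining form when there is one.
Viewing these matrices as real operators on $\mathbb F^n$, we have $B(X,Y)=\beta\tr(XY)$ with $\beta\geq n-2$.
Split the coordinates into blocks, $\mathbb F^n=\bigoplus_i\mathbb F^{n_i}$, with $b\leq n_i<2b$.

In the first three families,
\[
\Big(\frac{q-p}n\Big)^2+O(1/n)=\frac{\dim\kg-\dim\pg}{\dim\ggo}\leq\frac{c-1}{c+1},
\]
so $|q-p|\leq\sigma n$ for large $n$.
We give the $i$th block the signature $(p_i,q_i)$ determined by $p_1+\dots+p_i=\lfloor(n_1+\dots+n_i)p/n\rfloor$.
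Then $|p_i-n_ip/n|<1$, so the numbers $\sigma_i=(q_i-p_i)/n_i$ satisfy $|\sigma_i|\leq\tau$.
In particular $p_i,q_i\geq1$.

For the five families, in the order listed, let $\lgo$ be the block diagonal subalgebra
\[
\bigoplus\sog(p_i,q_i),\quad\bigoplus\spg(p_i,q_i),\quad\bigoplus\sog(p_i,q_i),\quad\bigoplus\sog^*(2n_i),\quad\ag\oplus\bigoplus\slg(n_i,\HH).
\]
Here $\ag\subset\pg$ consists of the traceless real matrices which are scalar on each block.
The other summands are non-compact and simple, and they come from a finite list that does not depend on $n$.

Let $g_\lgo$ be the orthogonal sum of inner products given by Lemma~\ref{lem:fibre}, together with any inner product on $\ag$.
Then $\Ric_\lgo$ is negative on $\lgo\cap\kg$, and there is a constant $\kappa'$, independent of $n$, such that
\[
\Ric_\lgo(X,X)+B_\lgo(X_\pg,X_\pg)\leq\kappa'\tr(X_\pg^2)\qquad\text{for all }X\in\lgo.
\]
Since $\tr\pi(X_\pg)^2=\beta\tr(X_\pg^2)-B_\lgo(X_\pg,X_\pg)$, condition \eqref{item:l} holds as soon as $\beta>\kappa'$.

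We also need the following bound. For any orthonormal family $\{T_r\}$ of block diagonal elements of $\ggo$,
\begin{equation}\label{casimir}
\sum_r|[T_r,U]|^2\leq\frac{32b}\beta|U|^2\qquad\text{for all }U\in\ggo.
\end{equation}
To see this, extend $\la X,Y\ra=\beta\tr(XY^t)$ to all real operators on $\mathbb F^n$.
The left side can only increase if $\{T_r\}$ is replaced by an orthonormal basis of all block diagonal real operators, such as the matrix units divided by $\sqrt\beta$.
The blocks have real dimension at most $8b$, so for this basis $\sum T_r^tT_r=\sum T_rT_r^t\leq(8b/\beta)\Id$.
Now use $|[T,U]|^2\leq2|TU|^2+2|UT|^2$.
In particular, \eqref{casimir} gives $C=O(1/n)$.

It remains to check condition \eqref{item:q}, which we do case by case.
For $i<j$, let $\qg_{ij}$ consist of the elements of $\ggo$ supported in the blocks $(i,j)$ and $(j,i)$.

\smallskip\noindent\textbf{Types $\sog(p,q)$, $\spg(p,q)$ and $\sog^*(2n)$.}
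Here $\qg=\bigoplus\qg_{ij}$.
The complexification of $\qg_{ij}$ is the tensor product of the standard representations of the $i$th and $j$th summands of $\lgo\otimes\CC$.
So the $\qg_{ij}$ are irreducible and pairwise inequivalent, and they are the only irreducible submodules.
In the first two types, $\theta$ is conjugation by the diagonal matrix of signs, which gives $\tr_{\qg_{ij}}\theta=\sigma_i\sigma_j\dim\qg_{ij}$.
In $\sog^*(2m)$ one has $\tr\theta=m$, so in the third type $\tr_{\qg_{ij}}\theta=(n_i+n_j)-n_i-n_j=0$.
As $\sigma_i\sigma_j\leq\gamma<\frac12$, inequality \eqref{criterion} holds for large $n$.

\smallskip\noindent\textbf{Type $\slg(n,\HH)$.}
An irreducible submodule $W\subset\qg$ lies in a weight space of $\ag$ with non-zero weight.
Then $\theta W$ has the opposite weight and is orthogonal to $W$.
So $\tr_W\theta=0$, and \eqref{criterion} holds for large $n$.

\smallskip\noindent\textbf{Type $\sug(p,q)$.}
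In this case $\lgo$ has a compact centralizer, and we need $\Gamma\neq\Id$.
Let $\zg\subset\kg$ consist of the traceless imaginary matrices which are scalar on each block.
Write $\qg=\zg\oplus\qg'\oplus\qg''$ orthogonally, where $\qg'$ consists of real matrices and $\qg''$ of imaginary ones.
As an $\lgo$-module, $\zg$ is trivial and
\[
\qg'\oplus\qg''\simeq\bigoplus_{i<j}(\RR^{n_i}\otimes\RR^{n_j}\otimes\CC)\oplus\bigoplus_iS^2_0(\RR^{n_i}),
\]
where $S_0^2$ denotes traceless symmetric tensors.
An irreducible submodule $W$ is therefore a line in $\zg$, or $\RR^{n_i}\otimes\RR^{n_j}\otimes\zeta$ with $0\neq\zeta\in\CC$, or $S_0^2(\RR^{n_i})$.
In the last two cases, $\tr_W\theta/\dim W$ equals $\sigma_i\sigma_j$ and $(\sigma_i^2n_i^2+n_i-2)/(n_i^2+n_i-2)$ respectively.
Both numbers are at most $\gamma$.

Fix $\delta>0$ with $2\gamma+(1+\delta)^2<2$.
Let $\Gamma$ be $1$ on $\qg'$, $1+\delta$ on $\qg''$ and $\delta/2$ on $\zg$.
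For $U\in\zg$, the map $\ad U$ vanishes on $\lgo\oplus\zg$, sends $\qg'$ into $\qg''$, and sends $\qg''$ into $\qg'$.
So \eqref{w} and \eqref{Rdiag} give
\[
\la R_\Gamma U,U\ra=\Big(\frac12+\frac{\delta^2/4-1-(1+\delta)^2}{4(1+\delta)}\Big)|U|^2=-\frac{3\delta^2}{16(1+\delta)}|U|^2.
\]
This settles the lines in $\zg$.

Now let $U\in\qg'$ or $U\in\qg''$.
By \eqref{casimir}, the pairs $(e_i,e_j)$ with a member in $\lgo\oplus\zg$ contribute $O(1/n)|U|^2$ to the sum $\sum w_{ij}(U)=|U|^2$.
The fractions in \eqref{Rdiag} are bounded in terms of $\delta$, and they are at most $(1+\delta)^2-2$ when $e_i,e_j\in\qg'\oplus\qg''$. Hence
\[
\la(R_\Gamma-\tfrac12\theta)U,U\ra\leq\tfrac14\big((1+\delta)^2-2+O(1/n)\big)|U|^2.
\]
Complex conjugation is an automorphism of $\ggo$ which preserves $\lgo$ and commutes with $\theta$ and $\Gamma$.
It therefore commutes with $R_\Gamma$.
It acts by $1$ on $\qg'$ and by $-1$ on $\qg''$, so the same bound holds on all of $\qg'\oplus\qg''$.
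Thus every irreducible submodule $W\subset\qg'\oplus\qg''$ satisfies
\[
\tr_WR_\Gamma\leq\tfrac14\big(2\gamma+(1+\delta)^2-2+O(1/n)\big)\dim W,
\]
which is negative for large $n$.

\smallskip
In all cases, Theorem~\ref{thm:shrink} applies when $n$ is large.
\end{proof}

\section{General isotropy}\label{sec:isotropy}

We end by extending Theorem~\ref{thm:trace} to homogeneous spaces.
Let $G$ be a connected Lie group, $H$ a compact subgroup, and $S$ a connected semisimple normal subgroup.
Denote their Lie algebras by $\ggo$, $\hg$ and $\sg$.
Put $\hg_0=\hg\cap\sg$, and let $\vg$ be the $B$-orthogonal complement of $\hg_0$ in $\sg$.

There are Cartan involutions $\theta$ of $\sg$ commuting with the compact group $\Ad(H)|_\sg$.
Any such $\theta$ commutes with $\ad\hg_0$, and so it fixes $\hg_0$ pointwise.
Hence $\sg=\hg_0\oplus\vg$, and $\theta$ preserves $\vg$.
The restriction of $\ip$ to $\vg$ defines an $S$-invariant \emph{standard metric} $g_\theta$ on the orbit $S/(S\cap H)$.

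\begin{theorem}\label{thm:isotropy}
For every $G$-invariant metric $g$ on $G/H$, there is a Cartan involution $\theta$ of $\sg$ commuting with $\Ad(H)$ such that
\[
\tr_{g_\theta}\big(\Ric_g|_{\vg}\big)\geq\scal(g_\theta).
\]
In particular, if $\Ric_g<0$ and $\vg\neq0$, then $S/(S\cap H)$ has a standard metric of negative scalar curvature.
\end{theorem}

\begin{proof}
Choose an $\Ad(H)$-invariant complement $\mg$ of $\hg$ in $\ggo$ containing $\vg$.
Formula \eqref{ric} remains valid, with $\{E_r\}$ a $g$-orthonormal basis of $\mg$, with $Z\in\mg$, and with the brackets projected to $\mg$ \cite[Cor.~7.38]{B}.
Let $\wg$ be the $g$-orthogonal complement of $\vg$ in $\mg$.
Then $Z\in\wg$, and $[\hg_0,\wg]\subset\wg\cap\sg=0$.
So, for $U\in\wg$, the derivation $A_U=\ad U|_\sg$ vanishes on $\hg_0$ and preserves $\vg$.

Let $\{T_l\}$ be an orthonormal basis of $\hg_0$ for $-B$.
Apply Lemma~\ref{lem:harmonic} to $Q=\Ad(H)|_\sg$, to $Y_0=\overline Z$, and to the spanning family formed by the $\overline{E_r}$ and the $T_l$.
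Since $[T_l,\theta T_l]=0$, we obtain \eqref{balanced} again.

We now follow the proof of Theorem~\ref{thm:trace}, with $\{e_i\}$ a basis of $\vg$ and $\{U_a\}$ a basis of $\wg$.
We extend $P$ by zero on $\hg_0$, and we replace $\tr\theta$ by $\tr\theta|_\vg$.
Then \eqref{symmetry} and \eqref{sumric} hold as before.
The only change is that the left side of \eqref{null} acquires the term
\[
\eta=\sum_{i,k}\frac{x_k}{x_i}(\mu_{ik}-\nu_{ik}),\qquad
\mu_{ik}=\sum_l\la[T_l,e_i],e_k\ra^2,\quad\nu_{ik}=\sum_l\la[e_i,e_k],T_l\ra^2.
\]
By the invariance of $B$, we have $\nu_{ik}=\sum_l\la[T_l,e_i],\theta e_k\ra^2$, so $\sum\mu_{ik}=\sum\nu_{ik}$.
Since $\ad T_l$ commutes with $P$, we have $x_i=x_k$ whenever $\mu_{ik}\neq0$.
Since $\nu_{ik}=\nu_{ki}$, we have $\sum\nu_{ik}x_k/x_i\geq\sum\nu_{ik}$.
Therefore $\eta\leq0$.

It follows that \eqref{null} holds with $\geq$ in place of equality, which is all that was needed to deduce \eqref{final}.
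By \eqref{ric} applied to $g_\theta$, the right side of \eqref{final} is now $\scal(g_\theta)$.
\end{proof}

\begin{remark}
For compact $S$ one has $\scal(g_\theta)\geq0$, and we recover the obstruction of \cite{JP}.
For a non-compact example, take the bundle $\SO_0(n,1)/\SO(n-2)$ of orthonormal $2$-frames of hyperbolic $n$-space.
Computing as in the derivation of \eqref{criterion}, with $\hg$ in place of $\lgo$, one finds
\[
4\scal(g_\theta)=\dim(\vg\cap\kg)-3\dim\pg+2\tr C=\frac{(2n-3)(n-7)}{n-1}.
\]
So this space has no $\SO_0(n,1)$-invariant metric with $\Ric<0$ when $n\geq7$.
\end{remark}

\begin{thebibliography}{DLM}

\bibitem[Ar]{Ar} R. Araujo, \emph{On the isometry group of immortal homogeneous Ricci flows}, arXiv:2310.18182.

\bibitem[Be]{B} A. Besse, \emph{Einstein manifolds}, Springer, 1987.

\bibitem[Bo]{Bo} C. B\"ohm, \emph{On the long time behavior of homogeneous Ricci flows}, Comment. Math. Helv. \textbf{90} (2015), 543--571.

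\bibitem[C]{C} K. Corlette, \emph{Flat $G$-bundles with canonical metrics}, J. Differential Geom. \textbf{28} (1988), 361--382.

\bibitem[DL]{DL} J. Der\'e, J. Lauret, \emph{On Ricci negative solvmanifolds and their nilradicals}, Math. Nachr. \textbf{292} (2019), 1462--1481.

\bibitem[DLM]{DLM} I. Dotti Miatello, M. L. Leite, R. Miatello, \emph{Negative Ricci curvature on complex simple Lie groups}, Geom. Dedicata \textbf{17} (1984), 207--218.

\bibitem[JP]{JP} M. Jablonski, P. Petersen, \emph{A step towards the Alekseevskii conjecture}, Math. Ann. \textbf{368} (2017), 197--212.

\bibitem[Kn]{Kn} A. Knapp, \emph{Lie groups beyond an introduction}, 2nd ed., Birkh\"auser, 2002.

\bibitem[Ko]{Ko} B. Kostant, \emph{The principal three-dimensional subgroup and the Betti numbers of a complex simple Lie group}, Amer. J. Math. \textbf{81} (1959), 973--1032.

\bibitem[LW1]{LW} E. A. Lauret, C. E. Will, \emph{Non-solvable Lie groups with negative Ricci curvature}, arXiv:1905.12572.

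\bibitem[LW2]{survey} J. Lauret, C. E. Will, \emph{On Ricci negative Lie groups}, arXiv:1912.06204.

\bibitem[LW3]{PRP} J. Lauret, C. E. Will, \emph{Prescribing Ricci curvature on homogeneous spaces}, arXiv:2010.03643.

\bibitem[LD]{LDo} M. L. Leite, I. Dotti de Miatello, \emph{Metrics of negative Ricci curvature on $\mathrm{SL}(n,\mathbb R)$, $n\geq3$}, J. Differential Geom. \textbf{17} (1982), 635--641.

\bibitem[Li]{Li} Z. Li, \emph{Negative Ricci curvature under direct sums and Levi extensions}, arXiv:2611.40752.

\bibitem[Lo]{Lo} J. Lohkamp, \emph{Metrics of negative Ricci curvature}, Ann. of Math. \textbf{140} (1994), 655--683.

\bibitem[M]{M} J. Milnor, \emph{Curvatures of left invariant metrics on Lie groups}, Adv. Math. \textbf{21} (1976), 293--329.

\bibitem[NN]{NN} Y. Nikolayevsky, Yu. G. Nikonorov, \emph{On solvable Lie groups of negative Ricci curvature}, Math. Z. \textbf{280} (2015), 1--16.

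\bibitem[RS]{RS} R. W. Richardson, P. J. Slodowy, \emph{Minimum vectors for real reductive algebraic groups}, J. London Math. Soc. \textbf{42} (1990), 409--429.

\bibitem[WZ]{WZ} M. Wang, W. Ziller, \emph{On normal homogeneous Einstein manifolds}, Ann. Sci. \'Ecole Norm. Sup. \textbf{18} (1985), 563--633.

\bibitem[W1]{W1} C. E. Will, \emph{Negative Ricci curvature on some non-solvable Lie groups}, Geom. Dedicata \textbf{186} (2017), 181--195.

\bibitem[W2]{W2} C. E. Will, \emph{Negative Ricci curvature on some non-solvable Lie groups II}, Math. Z. \textbf{294} (2020), 1085--1105.

\end{thebibliography}

\end{document}
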